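# Finite generation of adjoint rings with plurisubharmonic boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold and $L$ a $\mathbb Q$-line bundle with a semipositive singular metric whose multiplier ideal is trivial. We prove that $R(X,K_X+L)$ is finitely generated. No bigness, nefness or algebraicity of the singularities is assumed. We also prove a multigraded version on singular spaces. For a boundary that is merely nef, we determine exactly the dimensions and Kodaira dimensions in which finite generation holds. It first fails for fourfolds.

## 1. Introduction

We work over $\mathbb C$ and write line bundles additively. A *psh weight* $\varphi$ on a $\mathbb Q$-line bundle is a singular Hermitian metric $e^{-\varphi}$ whose local potentials are plurisubharmonic and not identically $-\infty$. A $\mathbb Q$-line bundle is *pseudoeffective* if it has a psh weight. For line bundles $D_1,\dots,D_r$ put
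$$D(a)=\sum a_iD_i,\qquad R(X;D_1,\dots,D_r)=\bigoplus_{a\in\mathbb N^r}H^0(X,D(a)).$$
For a $\mathbb Q$-line bundle, finite generation refers to any positive multiple that is a line bundle.

### Known results

Lazić [L1] proved two theorems under an extra hypothesis, Property $\mathcal L_A^G$. The first is finite generation of the log canonical ring of a projective klt pair. The second is finite generation of multigraded adjoint rings whose boundaries contain an ample divisor. The best results I know in this direction are the following.

- Both theorems hold unconditionally, by Birkar–Cascini–Hacon–McKernan [BCHM] and Fujino–Mori [FM]. Proofs without the minimal model program are in [L2, CaL].
- Fujino [Fuj] extended the first theorem to klt pairs in Fujiki's class $\mathcal C$.
- The 2026 preprints [O1, O2] announce log abundance and the existence of minimal models. These give finite generation for projective log canonical pairs. They are not used here.
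- Gongyo and Takayama [GT, Theorem 5.4] went beyond divisorial boundaries. They proved finite generation for projective generalised klt pairs whose nef part has a psh weight with *Lelong number zero at every point*.

### New results

**Theorem 1.** *Let $X$ be a compact Kähler manifold. Let $L$ be a $\mathbb Q$-line bundle with a psh weight $\varphi$ such that $e^{-\varphi}$ is locally integrable. Then $R(X,K_X+L)$ is finitely generated.*

By Skoda's theorem it suffices that all Lelong numbers be less than $1$, where $\log|z|^2$ has Lelong number $1$. This bound is optimal (Example 8). Even on projective manifolds, these boundaries need not come from generalised $\mathbb Q$-pairs (Example 10). Abundance is false for them (Example 9), so the theorem cannot be reached through good minimal models.

Theorem 1 is the case $r=1$, $Y=X$, $E=0$ of the main result.

**Theorem 2.** *Let $X$ be a normal compact complex variety and $\mu\colon Y\to X$ a bimeromorphic morphism from a compact Kähler manifold. Let $E$ be an effective $\mu$-exceptional divisor, with canonical section $s_E$. Let $D_1,\dots,D_r$ be line bundles on $X$ with*
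$$\mu^*D_i=k_i(K_Y+L_i-E)\ \text{ in }\operatorname{Pic}(Y)_{\mathbb Q},\qquad k_i\in\mathbb Q_{>0},$$
*where $L_i$ has a psh weight $\varphi_i$ such that $|s_E|^2e^{-\varphi_i}$ is locally integrable. Assume that each index $i$ satisfies one of the following conditions.*

*(a) $\kappa(D_i)\ge\kappa(D(a))$ for all $a\in\mathbb N^r\setminus\{0\}$.*

*(b) Whenever $|D(a)|\neq\emptyset$, there are rational numbers $c$ and $\varepsilon>0$ such that $L_i+c\mu^*D_i-\varepsilon M_a$ is pseudoeffective. Here $M_a$ is the moving part of $|\mu^*D(a)|$.*

*Then $R(X;D_1,\dots,D_r)$ is finitely generated.*

Condition (a) is automatic if $r=1$, and (b) is automatic if $L_i$ is big. For $r\ge2$ some condition is necessary (Example 8).

Theorem 2 contains both theorems of [L1] and the cited theorems of [Fuj] and [GT]. For a klt or generalised klt pair, write $K_Y+B_Y+M_Y$ for the pullback of the adjoint class to a log resolution. Take $E=\lceil -B_Y\rceil$ and $L=\{B_Y\}+M_Y$. If $M_Y$ has a psh weight with zero Lelong numbers, integrability follows from Skoda's theorem and Hölder's inequality. For a log smooth log canonical boundary $\Delta_i$ and an ample $A$, take $L_i=(1-\varepsilon)\Delta_i+(A+\varepsilon\Delta_i)$.

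**Corollary 3.** *Let $X$ be a compact Kähler manifold such that $-K_X$ has a psh weight with trivial multiplier ideal, for instance one with nonnegative Ricci curvature. Then every line bundle on $X$ has a finitely generated section ring.*

For projective $X$ and a smooth weight, this also follows from [GT].

The last theorem says exactly when nefness can replace the metric hypothesis.

**Theorem 4.** *Fix integers $0\le\kappa\le n$. The ring $R(X,K_X+B+M)$ is finitely generated for all projective generalised klt $\mathbb Q$-pairs with $\dim X=n$ and $\kappa(K_X+B+M)=\kappa$ if and only if $\kappa\le1$ or $\kappa\ge n-1$.*

*For $2\le\kappa\le n-2$ there are counterexamples with $X$ smooth, $B=0$, and both $M$ and $K_X+M$ nef line bundles on $X$.*

The positive half of Theorem 4 is a routine consequence of [BCHM] and [Fil]. The contribution is the counterexample in the smallest possible dimension, four. I claim no priority for counterexamples in large dimension, such as the one in Remark 7.

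**Origin of the methods.** Passing to the base of the Iitaka fibration is the strategy of [FM], which [GT] also follows. Here we never need a nef moduli part or a discriminant divisor to prove Theorem 2. We push forward a measure. Its positivity comes from Berndtsson–Păun theory, and its integrability from Fubini's theorem. Demailly's approximation then reduces the problem to the known case of big divisorial boundaries.

The fourfold combines Zariski's example [Zar] with the twist behind Serre's ruled surface (see [DPS]). The idea of realising a given ring as a ring of $\mathbb G_a$-invariants comes from Winkelmann [Win].

## 2. Tools

A pair is *sub-klt* if it satisfies the klt discrepancy condition, with a boundary that need not be effective. For a $\mathbb Q$-divisor $G$ on a projective variety $Z$, we regard $H^0(Z,G)$ as the space of rational functions $g$ with $g=0$ or $\operatorname{div}g+G\ge0$.

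**(T1) Veronese subrings.** A domain graded by a lattice is a finitely generated $\mathbb C$-algebra if and only if the subring $R'$ belonging to a sublattice of finite index is. Indeed, $R'$ is the ring of invariants of a finite group. Conversely, the part belonging to each coset is isomorphic, as an $R'$-module, to an ideal of $R'$.

**(T2) Big boundaries** ([BCHM], [CaL]; in this form [CoL, Theorem 3.2]). If $(V,\Delta_j)$ are projective klt pairs with $\Delta_j$ big $\mathbb Q$-divisors, then $R(V;K_V+\Delta_1,\dots,K_V+\Delta_l)$ is finitely generated. By (T1), the divisors may be rescaled by positive rationals and changed by $\mathbb Q$-linear equivalence.

**(T3) Perturbation.** On a compact manifold, let $\varphi,\chi$ be psh weights and $s$ a holomorphic section with $|s|^2e^{-\varphi}\in L^1_{\rm loc}$. Then for small $\delta>0$, both $|s|^2e^{-\varphi-\delta\chi}$ and $|s|^2e^{-(1-\delta)\varphi-\delta\chi}$ are locally integrable.

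Indeed, strong openness [GZ] gives $p>1$ with $|s|^2e^{-p\varphi}\in L^1_{\rm loc}$. Skoda's theorem gives $e^{-c\chi}\in L^1_{\rm loc}$ for small $c>0$. Now apply Hölder's inequality, and use that $\varphi$ is locally bounded above.

**(T4) Relative Bergman weights** ([Cao, Theorem 1.2], extending work of Berndtsson–Păun [BP]). Let $f\colon Y\to Z$ be a surjective morphism of compact Kähler manifolds with connected fibres. Let $m\geq1$, and let $\mathcal L$ be a line bundle with a psh weight $m\varphi$. Suppose that for almost every $z$ there is a nonzero $u\in H^0(Y_z,mK_{Y/Z}+\mathcal L)$ with $\int_{Y_z}|u|^{2/m}e^{-\varphi}<\infty$. Then $mK_{Y/Z}+\mathcal L$ has a psh weight which at almost every $y$ equals
$$\log\sup_u\frac{|u(y)|^2}{\big(\int_{Y_{f(y)}}|u|^{2/m}e^{-\varphi}\big)^m},$$
where $u$ runs over the nonzero sections on the fibre through $y$. If $f$ is bimeromorphic, this weight is simply $m\varphi+m\log|\operatorname{Jac}f|^2$.

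**(T5) From weights to divisors.** Let $Z$ be smooth and projective, $J$ a $\mathbb Q$-line bundle with a psh weight $\psi$, and $\Phi\ge0$ a $\mathbb Q$-divisor. Suppose that $|s_\Phi|^2e^{-\psi}\in L^1_{\rm loc}$, where $|s_\Phi|^2=\prod_P|s_P|^{2\operatorname{mult}_P\Phi}$. Then for every ample $\mathbb Q$-divisor $A$ there is an effective $\Gamma\sim_{\mathbb Q}J+A$ such that $(Z,\Gamma-\Phi)$ is sub-klt.

*Proof.* Take $l\ge2$ large and divisible, and let $\mathfrak a$ be the multiplier ideal of $l\psi$. By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal O_Z(l(J+A))\otimes\mathfrak a$ is globally generated.

Let $h_1,\dots,h_p$ be local generators of $\mathfrak a$. Demailly's approximation theorem [DK, Theorem 4.2 and its proof] gives $e^{l\psi}\le C\sum|h_j|^2$ locally. Hence $|s_\Phi|^2(\sum|h_j|^2)^{-1/l}$ is locally integrable.

Let $\rho\colon V\to Z$ be a log resolution of $\mathfrak a$ and $\Phi$, with $\mathfrak a\mathcal O_V=\mathcal O_V(-F)$. Integrability says that all coefficients of $F/l-\rho^*\Phi-K_{V/Z}$ are less than $1$. Let $l\Gamma$ be the divisor of a general section of $\mathcal O_Z(l(J+A))\otimes\mathfrak a$. Then $\rho^*(l\Gamma)-F$ is a general member of a free linear system. Since $1/l<1$, Bertini's theorem finishes the proof. ∎

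## 3. Moving the ring to a projective base

Let $\mu\colon Y\to X$ be as in Theorem 2. In this section $D_1,\dots,D_r$ are arbitrary line bundles on $X$. Write $R=\bigoplus R_a$ for their ring.

**The fibration.** Let $K$ be the field of quotients of elements of $R$ of equal multidegree. It is a subfield of the meromorphic function field of $X$, so it is finitely generated over $\mathbb C$. Taking common denominators, we find $b\in\mathbb N^r$ such that the quotients of elements of $R_b\neq0$ generate $K$.

Let $Z_0$ be the image of the map given by $|D(b)|$, and put $d=\dim Z_0$. Then $\mathbb C(Z_0)=K$, and $\kappa(D(a))\le d=\kappa(D(b))$ for all $a$.

Resolve $Y\dashrightarrow Z_0$, apply Hironaka's flattening theorem [Hir], and normalise. We obtain a smooth projective birational model $Z\to Z_0$ and a normal modification $W\to Y$ with an equidimensional surjection $W\to Z$. Choose a sequence of smooth blow-ups $\nu\colon Y'\to Y$ that factors through $W$. The manifold $Y'$ is Kähler. From now on we write $Y$ for $Y'$, with maps
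$$\mu\colon Y\to W\to X,\qquad f\colon Y\to W\to Z.$$
By equidimensionality:

$(*)$ A prime divisor of $Y$ that is not contracted by $Y\to W$ maps onto $Z$ or onto a prime divisor of $Z$. This applies in particular to every prime divisor that is not $\mu$-exceptional.

A prime divisor mapping onto $Z$ is called *horizontal*.

**Divisors on the base.** For an $\mathbb R$-divisor $T$ on $Y$ put
$$f_\flat T=\sum_P\ \min_{Q:\,f(Q)=P}\frac{\operatorname{mult}_QT}{\operatorname{mult}_Qf^*P}\ P,$$
where $P\subset Z$ and $Q\subset Y$ are prime divisors. This operation is monotone, superadditive and positively homogeneous.

Let $\Lambda\subset\mathbb Z^r$ be the group generated by $\{a:R_a\ne0\}$. For each element of a basis of $\Lambda$, choose a quotient of nonzero homogeneous elements of $R$ having that degree. Taking products gives nonzero meromorphic sections $t^a$ of $D(a)$, for $a\in\Lambda$, with
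$$t^{a+a'}=t^at^{a'},\qquad R_a\subset Kt^a.$$
Put $T(a)=\operatorname{div}(\mu^*t^a)$, and extend $T$ linearly to $\Lambda_{\mathbb R}$. Define the rational polyhedral cone
$$\sigma=\{a\in\Lambda_{\mathbb R}\cap\mathbb R_{\ge0}^r:\ \text{the horizontal part of }T(a)\text{ is effective}\}.$$
For $a\in\sigma$ set
$$G(a)=f_\flat T(a),\qquad N(a)=T(a)-f^*G(a).$$
Only finitely many prime divisors occur in the $T(a)$. Thus $G$ is linear on each cone of a finite rational subdivision of $\sigma$.

**Proposition 5.** *Let $a\in\sigma\cap\Lambda$, and let $F\ge0$ be a $\mu$-exceptional $\mathbb Q$-divisor.*

1. *$N(a)\ge0$.*
2. *$R=\bigoplus_{a'\in\sigma\cap\Lambda}H^0(Z,G(a'))\,t^{a'}$.*
3. *$H^0(Z,f_\flat(T(a)+F))=H^0(Z,G(a))$.*
4. *If $F$ is integral, then $h^0(Y_z,\mu^*D(a)+F)=1$ for general $z$. In particular $f$ has connected fibres.*

*Proof.* (1) The divisor $N(a)$ is the pullback of a $\mathbb Q$-Cartier divisor on $W$. That divisor is effective by $(*)$ and the definitions of $\sigma$ and $G$.

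(2) For $g\in K^\times$ and $a'\in\Lambda\cap\mathbb N^r$, the section $gt^{a'}$ is holomorphic exactly when $f^*\operatorname{div}g+T(a')\ge0$. This forces $a'\in\sigma$ and $\operatorname{div}g+G(a')\ge0$. The converse follows from (1).

(3) Suppose $\operatorname{div}g+f_\flat(T(a)+F)\ge0$. By $(*)$, the divisor $f^*\operatorname{div}g+T(a)$ has nonnegative coefficient along every prime divisor that is not $\mu$-exceptional. Since $X$ is normal, $gt^a\in R_a$. Now use (2). The other inclusion is clear.

(4) Choose an effective divisor $H$ on $Z$ such that $f_*\mathcal O_Y(\mu^*D(a)+F)\otimes\mathcal O_Z(H)$ is globally generated. By (2), $G(b)$ is big. So $\operatorname{div}g+jG(b)\ge H$ for some $j>0$ and $g\in K^\times$.

Let $u$ be a section of $\mu^*D(a)+F+f^*H$, viewed as a meromorphic section of $D(a)$. By (1), the product $u\cdot gt^{jb}$ has poles only along $F$. It therefore lies in $R_{a+jb}$, and so $u\in Kt^a$. Hence the direct image has rank at most one. The section $t^a$ shows that the rank is exactly one, and generic base change gives the claim. For connectedness, take $a=0$ and $F=0$. ∎

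If $d=0$, then $R=\mathbb C[\sigma\cap\Lambda]$, which is finitely generated by Gordan's lemma.

## 4. Proof of Theorem 2

We use Section 3 and may assume $d>0$. When passing to the blow-up $\nu\colon Y'\to Y$, replace $(L_i,\varphi_i,E)$ by
$$(\nu^*L_i,\ \nu^*\varphi_i,\ \nu^*E+K_{Y'/Y}).$$
The formula for $\mu^*D_i$ is preserved. So is integrability, by the change of variables formula.

### Step 1. Extracting an ample divisor from the base

We claim that for each $i$ there are $c_i\in\mathbb Q$ and a big $\mathbb Q$-divisor $H_i$ on $Z$ such that $L_i+c_i\mu^*D_i-f^*H_i$ is pseudoeffective.

In case (a) we have $\kappa(D_i)=d$. By Proposition 5, the $i$-th basis vector $e_i$ lies in $\sigma$, the divisor $G(e_i)$ is big, and $\mu^*D_i-f^*G(e_i)\sim_{\mathbb Q}N(e_i)\ge0$. Take $c_i=1$ and $H_i=G(e_i)$.

In case (b), let $H_0$ be the pullback to $Z$ of the hyperplane class of $Z_0$. It is big, and $\nu^*M_b-f^*H_0$ is effective. Apply (b) with $a=b$ and take $H_i=\varepsilon H_0$. This proves the claim.

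Choose an ample $\mathbb Q$-divisor $A$ on $Z$ such that every $H_i-A$ is big. Let $\chi_i$ be a psh weight on $L_i+c_i\mu^*D_i-f^*A$. For small rational $\delta>0$, the weight $(1-\delta)\varphi_i+\delta\chi_i$ on
$$L_i'=L_i+\delta c_i\mu^*D_i-\delta f^*A$$
still satisfies the integrability condition, by (T3). Moreover
$$K_Y+L_i'+\delta f^*A-E=(k_i^{-1}+\delta c_i)\,\mu^*D_i,$$
and the coefficient on the right is positive. After renaming, we may therefore assume
$$\mu^*D_i=k_i(K_Y+L_i+f^*A-E),\qquad |s_E|^2e^{-\varphi_i}\in L^1_{\rm loc}.\tag{4.1}$$

For $a\in\sigma$ put
$$k(a)=\sum a_ik_i,\qquad G^+(a)=f_\flat\big(T(a)+k(a)E\big)\ \ge\ G(a).$$
The function $G^+$ is superadditive. By Proposition 5(3),
$$H^0(Z,G^+(a))=H^0(Z,G(a))\qquad\text{for }a\in\sigma\cap\Lambda.\tag{4.2}$$

### Step 2. Descending the weight

Call a nonzero $a\in\sigma\cap\Lambda$ *divisible* if $m=k(a)$ is an integer and $G(a)$, $G^+(a)$ and $mA$ are integral. Every rational ray of $\sigma$ contains such a point.

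**Proposition 6.** *Let $a$ be divisible, $m=k(a)$, and $\Phi=(G^+(a)-G(a))/m$. Then*
$$J=\tfrac1mG^+(a)-K_Z-A$$
*has a psh weight $\psi$ such that $|s_\Phi|^2e^{-\psi}$ is locally integrable.*

*Proof.* Put $\varphi=\sum a_ik_i\varphi_i/m$. This is a convex combination of the $\varphi_i$, so $|s_E|^2e^{-\varphi}$ is locally integrable. By (4.1), $m\varphi$ is a psh weight on the line bundle
$$\mathcal L=\mu^*D(a)+mE-mK_Y-f^*(mA).$$

*Definition of $\psi$.* Let $U\subset Z$ be a small coordinate ball, with $dz=dz_1\wedge\dots\wedge dz_d$. Let $\alpha$ be a frame of $mA$ on $U$, and let $g$ be a meromorphic function on $U$ with divisor $-G^+(a)|_U$. Then
$$u=f^*(g\alpha^{-1})\cdot\mu^*t^a\cdot s_E^m$$
is a meromorphic section of $mK_Y+\mathcal L$ over $f^{-1}(U)$. Its divisor is the restriction of
$$N^+=T(a)+mE-f^*G^+(a).$$
The expression $|u|^{2/m}e^{-\varphi}$ is a measure on $f^{-1}(U)$. Let $e^{-\psi_U}$ be the density of its pushforward. That is, for general $z$,
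$$e^{-\psi_U(z)}=\int_{Y_z}\Big|\frac{u}{dz^m}\Big|^{2/m}e^{-\varphi}.$$
Multiplying the frame $g\,\alpha^{-1}dz^{-m}$ of $mJ$ by a unit $w$ multiplies the right side by $|w|^{2/m}$. So the $\psi_U$ transform as the local potentials of a metric on $J$.

*Integrability.* Let $h$ be a local equation of $m\Phi$. The divisor of $f^*h\cdot u$ is $N(a)+mE$, and $N(a)\ge0$. Hence, locally on $f^{-1}(U)$,
$$|f^*h\cdot u|^{2/m}e^{-\varphi}\le C\,|s_E|^2e^{-\varphi}.$$
Since $f$ is proper, Fubini's theorem gives $|h|^{2/m}e^{-\psi_U}\in L^1_{\rm loc}(U)$. In particular the fibre integral is finite for almost every $z$.

*Plurisubharmonicity on an open set.* By Proposition 5(4), $u/dz^m$ spans $H^0(Y_z,mK_{Y/Z}+\mathcal L)$ for general $z$. So (T4) applies, and the psh weight it provides equals
$$\log|u/dz^m|^2+m\,\psi_U\circ f$$
almost everywhere. Put $\Omega=Y\setminus\operatorname{Supp}N^+$. On $\Omega\cap f^{-1}(U)$ the first term is pluriharmonic. Thus $\psi_U\circ f$ agrees almost everywhere on this set with a psh function $\theta$.

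Let $Z_1\subset Z$ be a dense Zariski open set over which $f$ is smooth and every fibre meets $\Omega$. Near a point of $\Omega$ over $Z_1\cap U$, choose product coordinates for $f$. Restricting $\theta$ to almost any slice transverse to the fibres shows that $\psi_U$ agrees almost everywhere with a psh function.

Two psh functions that agree almost everywhere are equal. So these representatives glue to a psh weight $\psi$ on $J|_{Z_1}$. For the same reason, with this choice of representative, $\psi_U\circ f=\theta$ everywhere on $\Omega\cap f^{-1}(Z_1\cap U)$.

*Extension to $Z$.* Let $P\subset Z\setminus Z_1$ be a prime divisor. Choose a prime divisor $Q$ with $f(Q)=P$ that attains the minimum defining $G^+(a)$. Then $Q\not\subset\operatorname{Supp}N^+$, so a general point $y\in Q$ lies in $\Omega$.

Near such a point, $f$ has the form $(y_1^e,y_2,\dots,y_d)$ in suitable coordinates, and is therefore open. Since $\theta$ is bounded above near $y$, the function $\psi_U$ is bounded above near $f(y)$. These points $f(y)$ cover a dense Zariski open subset of $P$.

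Hence $\psi$ extends as a psh weight outside an analytic set of codimension at least two, and then to all of $Z$. The integrability statement is unaffected by changes on a null set. ∎

Apply (T5) with the ample divisor $A/2$. For each divisible $a$ we get an effective $\mathbb Q$-divisor $\Gamma$ with
$$\tfrac1mG(a)\sim_{\mathbb Q}K_Z+(\Gamma-\Phi)+\tfrac12A,\qquad (Z,\Gamma-\Phi)\text{ sub-klt}.\tag{4.3}$$

### Step 3. Reduction to big boundaries

Subdivide $\sigma$ into finitely many rational simplicial cones $\tau$ on which $G$ is linear. The subrings $R_\tau=\bigoplus_{a\in\tau\cap\Lambda}R_a$ span $R$, so it suffices to treat one of them. Choose divisible points $a_1,\dots,a_l$, one on each extremal ray of $\tau$. By (T1), it suffices to show that
$$R'=\bigoplus_{n\in\mathbb N^l}R_{\sum n_ja_j}$$
is finitely generated.

Let $m_j,\Phi_j,\Gamma_j$ be the data of (4.3) for $a_j$. On a common log resolution $\rho\colon V\to Z$ write
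$$\rho^*(K_Z+\Gamma_j-\Phi_j)=K_V+\Theta_j^+-\Theta_j^-,$$
where $\Theta_j^\pm$ are effective and have no common component. Then $(V,\Theta_j^+)$ is klt and $\rho_*\Theta_j^-\le\Phi_j$. Put
$$C_j=\rho^*G(a_j)+m_j\Theta_j^-\ \sim_{\mathbb Q}\ m_j\big(K_V+\Theta_j^++\tfrac12\rho^*A\big).$$
The divisor $\rho^*A$ is semiample and big. So $\Theta_j^++\frac12\rho^*A$ is $\mathbb Q$-linearly equivalent to a big klt boundary. By (T2), $R(V;C_1,\dots,C_l)$ is finitely generated.

We have $C_j\ge\rho^*G(a_j)$ and $\rho_*C_j\le G^+(a_j)$. Let $a=\sum n_ja_j$. Linearity of $G$ on $\tau$ and superadditivity of $G^+$ give inclusions of subspaces of $K$:
$$H^0(Z,G(a))\subset H^0\big(V,\textstyle\sum n_jC_j\big)\subset H^0(Z,G^+(a)).$$
By (4.2) these are equalities. Thus $R'\cong R(V;C_1,\dots,C_l)$. This proves Theorem 2, and hence Theorem 1. ∎

*Proof of Corollary 3.* Let $D$ be a line bundle. If $\kappa(D)=-\infty$, its ring is $\mathbb C$. Otherwise $D$ is pseudoeffective. By (T3), $L=-K_X+\delta D$ satisfies the hypothesis of Theorem 1 for small rational $\delta>0$, and $K_X+L=\delta D$. ∎

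## 5. Nef boundaries: proof of Theorem 4

For a projective generalised klt $\mathbb Q$-pair, on every sufficiently high log resolution we have
$$\mu^*(K_X+B+M)=K_Y+B_Y+M_Y.$$
Here $M_Y$ is a nef $\mathbb Q$-divisor, $(Y,B_Y)$ is sub-klt, and $E=\lceil-B_Y\rceil$ is effective and $\mu$-exceptional.

### 5.1. The positive cases

Apply Section 3 with $r=1$ to a Cartier multiple $D_1=k(K_X+B+M)$.

**Case $\kappa\le1$.** Either $Z$ is a point, or $G(1)$ is an ample $\mathbb Q$-divisor on a curve. Proposition 5(2) gives finite generation.

**Case $\kappa=n$.** Up to Veronese subrings, the ring is that of the big divisor $D'=K_Y+\{B_Y\}+M_Y$. Write $D'\sim_{\mathbb Q}H+F$ with $H$ ample and $F\ge0$. For small rational $\varepsilon>0$,
$$(1+\varepsilon)D'\sim_{\mathbb Q}K_Y+(\{B_Y\}+\varepsilon F)+(M_Y+\varepsilon H).$$
The first bracket is a klt boundary and the second is ample. So (T2) applies.

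**Case $\kappa=n-1\geq 2$.** Take $a>0$ sufficiently divisible, and put
$$m=ka,\qquad G^+=f_\flat(T(a)+mE),\qquad\Phi=(G^+-G(a))/m.$$
The general fibre of $f$ is a curve. By Proposition 5(4), no multiple of $N(a)+E$ moves on it. Hence $N(a)$ and $E$ have no horizontal components. So $B'=B_Y-N(a)/m$ is a sub-klt boundary that is effective over the generic point of $Z$, and
$$K_Y+B'+M_Y\sim_{\mathbb Q}f^*G(a)/m.$$

In this situation Filipazzi's canonical bundle formula [Fil, Theorem 1.4] gives a smooth projective birational model $\rho\colon V\to Z$ with
$$\rho^*G(a)/m\sim_{\mathbb Q}K_V+\Theta+M_V.$$
Here $M_V$ is a nef $\mathbb Q$-divisor, and $\Theta$ has simple normal crossing support and coefficients less than $1$. Moreover $\rho_*\Theta=\sum(1-t_P)P$, where $t_P$ is the log canonical threshold of $f^*P$ for $(Y,B')$ over the generic point of $P$.

Given $P$, let $Q$ attain the minimum defining $G^+$. Put $e=\operatorname{mult}_Qf^*P$ and $\beta=\operatorname{mult}_P\Phi$. Then $\operatorname{mult}_Q(E+N(a)/m)=e\beta$, so $\operatorname{mult}_QB'\ge-e\beta$. Therefore $t_P\le(1+e\beta)/e\le1+\beta$.

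Writing $\Theta=\Theta^+-\Theta^-$ as before, we obtain $\rho_*\Theta^-\le\Phi$. The inclusions at the end of Step 3 now identify our ring, up to Veronese subrings, with that of the big divisor $K_V+\Theta^++M_V$. The previous case applies.

### 5.2. A threefold with an additive group action

Let $C=\{c=0\}\subset\mathbb P^2$ be a smooth cubic and $H$ the class of a line. Let
$$\pi\colon Y_0=\mathbb P(\mathcal O\oplus\mathcal O(3))\to\mathbb P^2$$
be the bundle of one-dimensional quotients, with tautological class $\xi$. It has fibre coordinates $u\in H^0(\xi-3\pi^*H)$ and $v\in H^0(\xi)$. The bundle $A=\xi+\pi^*H$ is very ample, and
$$H^0(Y_0,jA)=\bigoplus_{i=0}^jH^0(\mathbb P^2,\mathcal O(4j-3i))\,u^{j-i}v^i.$$
In particular $R(Y_0,A)$ is generated in degree one.

Let $t\in\mathbb G_a$ act over $\mathbb P^2$ by $u\mapsto u$, $v\mapsto v+tcu$. The action fixes the surface $F=\pi^{-1}(C)$ pointwise. The invariant sections form the kernel of $cu\,\partial/\partial v$, so
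$$H^0(Y_0,jA)^{\mathbb G_a}=H^0(\mathbb P^2,\mathcal O(4j))\,u^j.\tag{5.1}$$

The restriction of $H^0(Y_0,3A)$ to the irreducible surface $F$ has dimension $36+27+18+9=90$. Choose very general points $q_1,\dots,q_{60}\in F\setminus\{u=0\}$, and put $p_i=\pi(q_i)$. Then:

- the $q_i$ impose independent conditions on $|3A|$;
- the $p_i$ are distinct, and the degree zero bundle $\mathcal O_C(20H-\sum p_i)$ is not torsion.

Let $Y$ be the blow-up of $Y_0$ at the $q_i$, with exceptional divisors $E_i$. Put $L=5A-\sum E_i$. The action lifts to $Y$ and to $L$.

*The bundle $L$ is very ample.* In the embedding given by $A$, the points $q_i$ impose independent conditions on cubic forms. Their ideal sheaf is therefore $4$-regular, and so is generated by quartics. Thus $4A-\sum E_i$ is free. Together with the blow-down, it embeds $Y$ in some $Y_0\times\mathbb P^N$, and $L$ is the restriction of $A\boxtimes\mathcal O(1)$.

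*The invariant ring.* Let $S$ be the blow-up of $\mathbb P^2$ at the $p_i$, with exceptional curves $e_i$, and put $P=20H-\sum e_i$. Since $\pi$ is smooth and $u(q_i)\ne0$, a section $hu^{5j}$ has the same multiplicity at $q_i$ as $h$ has at $p_i$. So (5.1) gives
$$R(Y,L)^{\mathbb G_a}\cong R(S,P).\tag{5.2}$$

Let $\widetilde C$ be the strict transform of $C$. Then $P\sim17H+\widetilde C$ and $P\cdot\widetilde C=0$, so $P$ is nef and big. It is not semiample, because $P|_{\widetilde C}$ is not torsion. A nef and big divisor on a normal projective variety has a finitely generated ring only if it is semiample [Laz, Theorem 2.3.15]. Hence the ring (5.2) is not finitely generated.

### 5.3. Twisting over an elliptic curve

Let $\mathbb Z[\mathrm i]$ act on $\mathbb C\times Y$ by
$$\lambda\cdot(z,y)=(z+\lambda,\ (\operatorname{Im}\lambda)\cdot y),$$
using the $\mathbb G_a$-action on $Y$. The quotient is a compact complex fourfold $X$. It is a fibre bundle $p\colon X\to C_0=\mathbb C/\mathbb Z[\mathrm i]$ with fibre $Y$. Every $\mathbb G_a$-linearised line bundle $N$ on $Y$ descends to a line bundle $N_X$ on $X$, and $K_X=(K_Y)_X$.

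*Projectivity and nefness.* Since $L$ is very ample, $X$ embeds in $\mathbb P(p_*L_X)$, so $X$ is projective.

The group $\mathbb G_a$ acts on $H^0(Y,N)$ by $\exp(t\mathfrak n)$ with $\mathfrak n$ nilpotent. So $p_*N_X$ is a flat bundle with unipotent monodromy. It is an iterated extension of trivial line bundles, hence nef. If $N$ is globally generated, then $N_X$ is a quotient of $p^*p_*N_X$, and so $N_X$ is nef.

*Sections.* We claim that
$$H^0(X,N_X)=H^0(Y,N)^{\mathbb G_a}.\tag{5.3}$$
A section of $N_X$ is a holomorphic map $w\colon\mathbb C\to H^0(Y,N)$ with
$$w(z+1)=w(z),\qquad w(z+\mathrm i)=e^{\mathfrak n}w(z).$$
Suppose $w\neq0$, and let $j$ be maximal with $\mathfrak n^jw\not\equiv0$. Then $\mathfrak n^jw$ is doubly periodic, so it is a constant $\gamma\ne0$.

If $j\ge1$, then $w_1=\mathfrak n^{j-1}w$ satisfies $w_1(z+1)=w_1(z)$ and $w_1(z+\mathrm i)=w_1(z)+\gamma$. Its derivative is doubly periodic, so $w_1$ is affine. Having period $1$, it is constant. This contradicts $\gamma\ne0$. Hence $j=0$, and $w$ is a constant in $\ker\mathfrak n$. This proves (5.3).

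*The counterexample.* Choose $k>0$ such that $kL-K_Y$ is globally generated, and put $M=(kL-K_Y)_X$. Then $M$ and $K_X+M=kL_X$ are nef. By (5.2) and (5.3),
$$R(X,K_X+M)\cong R(S,kP).$$
This ring is not finitely generated, and $\kappa(K_X+M)=2$.

For general $2\le\kappa\le n-2$, take $X\times\mathbb P^{\kappa-2}\times C_0^{\,n-\kappa-2}$ with the nef bundle $M\boxtimes\mathcal O(\kappa)\boxtimes\mathcal O$. The adjoint bundle is nef. Its ring is that of $kP\boxtimes\mathcal O(1)$ on $S\times\mathbb P^{\kappa-2}$, which is again nef, big and not semiample. This completes the proof of Theorem 4. ∎

**Remark 7.** Corollary 3 also fails if $-K_X$ is only nef. Take a linear representation of $\mathbb G_a^g$ whose invariant ring is not finitely generated [Nag]. Twist its projective space over $C_0^{\,g}$ as above. The resulting manifold has nef anticanonical bundle. The proof of (5.3), applied one variable at a time, identifies its anticanonical ring with a Veronese subring of the invariant ring.

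## 6. Examples concerning the hypotheses

Let $C_0$ be an elliptic curve, $\eta$ a non-torsion line bundle of degree zero on it, and $A$ an ample line bundle. Both have smooth semipositive metrics. In each example, $\pi$ is the projection of a projective bundle and $\xi$ is its tautological class.

**Example 8 (sharpness).** The nonzero pieces of $R(C_0;\eta,A)$ have degrees $(0,0)$ and $(i,j)$ with $j\ge1$. This monoid is not finitely generated, so neither is the ring. Since $K_{C_0}=0$, the alternative (a) or (b) cannot be omitted from Theorem 2.

The same ring is $R(X,\xi)$ for $X=\mathbb P(\eta\oplus A)$. Let $\Sigma\in|\xi-\pi^*A|$ be the section given by the quotient $\eta$. Then $\xi=K_X+L$ with
$$L=\Sigma+(2\xi-\pi^*\eta),$$
and the bracket has a smooth semipositive metric. So $L$ has a psh weight $\varphi$ with all Lelong numbers at most $1$, and with $e^{-c\varphi}\in L^1_{\rm loc}$ for every $0<c<1$. Thus the log canonical analogue of Theorem 1 is false.

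**Example 9 (abundance fails).** On $X=\mathbb P(\mathcal O\oplus\eta)$, the bundle $-K_X=2\xi-\pi^*\eta$ has a smooth semipositive metric. Theorem 1 applies to $L=-2K_X$. But $K_X+L$ is nef, with Kodaira dimension $0$ and numerical dimension $1$.

**Example 10 (a boundary that does not come from a generalised $\mathbb Q$-pair).** Symmetric real $4\times4$ matrices define divisor classes on $C_0^4$. Such a class is pseudoeffective exactly when the matrix is positive semidefinite, and it then contains a smooth semipositive form. The matrix
$$Q(y)=\begin{pmatrix}y&2\\2&2y\end{pmatrix}\oplus\begin{pmatrix}2&y\\y&1\end{pmatrix}$$
is positive semidefinite only for $y=\sqrt2$.

Let $N_1,N_2$ be line bundles with classes $Q(1),Q(2)$. Put $X=\mathbb P(N_1\oplus N_2)$, with disjoint sections $\Sigma_j\in|\xi-\pi^*N_j|$. Then
$$\xi\equiv(2-\sqrt2)\Sigma_1+(\sqrt2-1)\Sigma_2+\pi^*Q(\sqrt2),$$
so $L=\xi$ has a psh weight with trivial multiplier ideal.

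Suppose that $L\equiv B+M$, where $B$ is an effective $\mathbb Q$-divisor and $M$ is the birational pushforward of a nef divisor. Put $\beta=\operatorname{mult}_{\Sigma_1}B$. Since $M$ is a limit of movable classes, $(\xi-\beta\Sigma_1)|_{\Sigma_1}\equiv Q(2-\beta)$ is pseudoeffective. This forces $\beta=2-\sqrt2$, contradicting the rationality of $B$.
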